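\documentclass[11pt]{amsart}

\usepackage[hmarginratio={1:1}]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand\defword[1]{\textbf{#1}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\DD{\mathbb{D}}
\newcommand\Card{\mathrm{Card}}
\newcommand\bG{\mathbf{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\fM{\mathfrak{M}}
\newcommand\Einc{\mathcal{E}^{\mathrm{inc}}}
\newcommand\SBor{\mathbf{SBor}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Clop{\mathrm{Clop}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Vtx{\mathsf{Vertex}}
\newcommand\Edg{\mathsf{Edge}}
\newcommand\tm{\mathbf{1}}
\newcommand\Cantor{2^\N}
\newcommand\leae{\le_{\mathrm{ae}}}
\newcommand\uhr{{\upharpoonright}}
\newcommand\wh[1]{\widehat{#1}}
\newcommand\set[1]{\{#1\}}
\newcommand\sem[1]{[\![#1]\!]}

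\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}

\theoremstyle{plain}
\newtheorem{propn}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}

\title[Borel reducibility is not a lattice]{The countable Borel equivalence relations do not form a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the countable Borel equivalence relations, ordered by Borel reducibility, do not form a lattice: there are two treeable relations with neither a meet nor a join.
This answers a question of Kechris and Macdonald.
The proof identifies an interval of this order with a poset of Borel families, which can be viewed as cardinals in a Borel topos of Helfer, Lutz and Shinko, where the existence of a meet can be equivalent to an instance of excluded middle.
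We also show that the first-order theory of the order is computably isomorphic to true second-order arithmetic, and that the theories of Borel reducibility on Borel and on analytic equivalence relations are undecidable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The theory of \emph{Borel reducibility} compares the sizes of quotients of standard Borel spaces, using only those injections which lift to Borel maps (see \S\ref{subsec:ers}).
Its most studied part concerns \emph{countable} Borel equivalence relations, whose bireducibility classes form a poset \( \DD \).
This poset begins with a chain \( 0 < 1 < \cdots < \aleph_0 < 2^{\aleph_0} < E_0 \) and has a greatest element.
Adams and Kechris \cite{AK} showed that the part in between is large: the Borel subsets of \( \Cantor \), ordered by inclusion, embed into it.

Kechris and Macdonald \cite{KM} discovered that \( \DD \) nevertheless obeys many of the laws of cardinal arithmetic, since it is a cardinal algebra in the sense of Tarski \cite{Tar}.
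For instance, increasing sequences have least upper bounds, and if one countable subset of \( \DD \) lies below another, then some element lies between the two.
These are weak forms of the existence of meets and joins, and they suggest two questions:
\begin{enumerate}[1.]
\item Is \( \DD \) a lattice?
\item Can the first-order laws of \( \DD \) be listed? If not, how complicated are they?
\end{enumerate}
Question (1) goes back to \cite{KM}.
Chen and Kechris \cite{CK} made progress in the positive direction, proving that the universally structurable relations form a large sublattice of \( \DD \).
Question (2) is the analogue of the one answered for the Turing degrees by Simpson \cite{Sim}.
In this paper we answer both.

An embedding into \( \DD \) is of little help with these questions, as it gives no information about the elements outside its image.
What we need is an entire \emph{interval} of \( \DD \) which can be computed and in which something goes wrong.
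Ours can be described using the \emph{Borel topos} of Helfer, Lutz and Shinko \cite{HLS}.
Their idea is that Borel mathematics is ordinary mathematics carried out in an intuitionistic universe, in which the Borel predicates are the \emph{decidable} ones and an existential quantifier can destroy decidability.
From this point of view, a Borel family of sets \( (P_t)_{t \in \Cantor} \) is a single set \( P \), and it has a cardinality.
To form the minimum of this cardinality and \( 1 \), one has to decide whether \( P \) is inhabited, and this cannot be done if \( \set{t \mid P_t \ne \emptyset} \) is not Borel.
So the cardinals of the topos do not form a lattice, and our task is to find them inside \( \DD \).

We do so by replacing each point of \( P_t \) with a copy of an equivalence relation \( R_t \), taken from a sufficiently rigid family.
This way of turning uniformization problems into reducibility problems is due to Adams and Kechris \cite{AK}; see also \cite{Gao,Hjo}.
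The particular relations \( R_t \), and the argument for their rigidity, come from Ioana \cite{Ioa}.

Rigidity of this kind only holds almost everywhere, and it tells us little about the restrictions of \( R_t \) to null sets.
One response is to discard null sets in the definition of reducibility, as in \cite{CM}.
We instead make them harmless.
There is a standard Borel space of codes for null sets, rich enough to cover every Borel family of null sets uniformly.
Summing over all codes gives a single countable Borel equivalence relation \( N \) which absorbs every null part of every \( R_t \), but to which no \( R_t \) reduces.
Above \( N \), the measure-theoretic information becomes exact.

\subsection{Main results}
Our first theorem answers question (1).
\begin{mainthm}[see Corollary~\ref{cor:not-lattice}]
  There are two treeable countable Borel equivalence relations which have neither a meet nor a join in \( \DD \).
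\end{mainthm}
It is deduced from a description of an interval.
Let \( \Card \) be the poset of standard Borel spaces over \( \Cantor \), ordered by the existence of a fibre-preserving Borel injection.
As we explain in \S\ref{sec:cardinals}, these are the cardinals of the decidable subsets of the continuum in a slice of the topos \( \Einc \) of \cite{HLS}.
\begin{mainthm}[see Theorem~\ref{thm:interval}]
  The poset \( \Card \) is isomorphic to a closed interval of \( \DD \), all of whose elements are treeable.
\end{mainthm}
The same control over null sets lets us code graphs in \( \DD \), and this answers question (2).
\begin{mainthm}[see Theorem~\ref{thm:theory}]
  The first-order theory of \( (\DD, \le) \) is computably isomorphic to the set of true sentences of second-order arithmetic.
\end{mainthm}
In particular, this theory is undecidable, and it depends on the ambient set theory.
Although \( \Card \) has an interpretation in the topos, we give all of the proofs in external terms, so that they can be checked without any knowledge of sheaves.

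\subsection{Further results}
We also obtain the following:
\begin{itemize}
\item In \S\ref{subsec:examples}, we show that the Boolean algebra of Borel subsets of \( \Cantor \) is an interval of \( \DD \), and that there is a non-smooth \( E \) such that \( (k+1)E \) is an immediate successor of \( kE \) for all \( k \ge 1 \).
\item In the same place, we show that the Borel \emph{isomorphism} types of countable Borel equivalence relations, ordered by invariant embeddability, do not form a lattice either.
\item In \S\ref{subsec:arithmetic}, we show that Borel reducibility has an undecidable theory on any class lying between the countable Borel and the analytic equivalence relations.
For the classes of all Borel and of all analytic equivalence relations, we obtain the exact complexity once disjoint sum is added to the language.
\end{itemize}

\subsection{Statement on AI usage.}
This paper was written by an AI system.

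\section{Preliminaries}
Our references are \cite{Kec} for descriptive set theory and \cite{JKL,KecCBER} for countable Borel equivalence relations.

\subsection{Borel reducibility} \label{subsec:ers}
All equivalence relations below are analytic equivalence relations on (possibly empty) standard Borel spaces.
A \defword{reduction} of \( E \) to \( F \) is a Borel map \( f \) with \( x \mathrel{E} x' \iff f(x) \mathrel{F} f(x') \).
We write \( E \le_B F \) if there is one, and \( E \sim_B F \) if also \( F \le_B E \).
We write \( \oplus \) for finite or countable disjoint sums, and \( kE \) for the sum of \( k \le \aleph_0 \) copies of \( E \).

An equivalence relation is \defword{countable} if its classes are, and \( \DD \) is the poset of \( \sim_B \)-classes of countable Borel equivalence relations.
We often use the same name for a relation and its class.
In a poset, \( a \) \defword{covers} \( n \) if \( n < a \) and no element lies strictly between them.

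The following fact is standard.
\begin{lem} \label{lem:splitting}
  Let \( D \), \( E \) and \( F \) be countable Borel equivalence relations, with \( E \le_B F \).
  \begin{enumerate}[(i)]
  \item For any reduction \( f \) of \( E \) to \( F \), the saturation \( Y \) of the image of \( f \) is Borel, and \( E \sim_B F \uhr Y \).
  Hence \( F \sim_B E \oplus H \) for some countable Borel \( H \).
  \item If \( E \oplus D \le_B E \), then \( F \oplus D \le_B F \).
  \end{enumerate}
\end{lem}
\begin{proof}
  The Borel set \( \set{(y,x) \mid y \mathrel{F} f(x)} \) has countable sections.
  By the Lusin-Novikov theorem \cite[Theorem~18.10]{Kec}, its projection \( Y \) is Borel and it has a Borel uniformization, which reduces \( F \uhr Y \) to \( E \).
  Taking \( H \) to be the restriction of \( F \) to the complement of \( Y \) gives (i).
  For (ii), we have \( F \oplus D \sim_B E \oplus D \oplus H \le_B E \oplus H \sim_B F \).
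\end{proof}

\subsection{Reductions almost everywhere} \label{subsec:ae}
Let \( E \) be the orbit equivalence relation of a Borel action of a countable group which preserves an ergodic probability measure.
An \defword{a.e.\ reduction} of \( E \) to \( F \) is a reduction of \( E \uhr C \) to \( F \), for some conull Borel set \( C \); by shrinking \( C \), we may assume that it is invariant.
We write \( E \leae F \) if there is one.

We use two facts without further comment.
First, by ergodicity, an invariant Borel map into a standard Borel space is constant almost everywhere.
Second, if \( w \mapsto \nu_w \) is a Borel assignment of probability measures on \( X \) and \( B \subset P \times X \) is Borel, then \( w \mapsto \nu_w(B_w) \) is Borel \cite[Theorem~17.25]{Kec}.

\begin{lem} \label{lem:all-or-nothing}
  With \( E \) as above, let \( f \) be an a.e.\ reduction of \( E \) to \( H \), and let \( g \) be a reduction of \( F \) to \( H \).
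  Then either \( E \leae F \), or there is an invariant conull Borel set \( C \) such that no point of \( f(C) \) is \( H \)-equivalent to a value of \( g \).
\end{lem}
\begin{proof}
  The set of \( x \) such that \( f(x) \mathrel{H} g(y) \) for some \( y \) is analytic and invariant, so it is null or conull.
  If it is null, remove from the domain of \( f \) the saturation of a null Borel set containing it.
  If it is conull, the Jankov-von Neumann theorem \cite[Theorem~18.1]{Kec} gives a measurable map \( x \mapsto y(x) \) on it with \( f(x) \mathrel{H} g(y(x)) \).
  This map is Borel on a conull Borel set, and there it is a reduction of \( E \) to \( F \).
\end{proof}

\subsection{The Borel topos} \label{subsec:topos}
Let \( \SBor \) be the category of standard Borel spaces and Borel maps.
Two topoi of sheaves on \( \SBor \) are studied in \cite{HLS}.
We use the one denoted there by \( \Einc \), whose topology is generated by the countable Borel partitions.
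It is the appropriate one here because a reduction must be defined on the given space, and not merely on some space surjecting onto it.

For \( X \in \SBor \), the functor \( \wh X = \SBor(-,X) \) is a sheaf, and \( X \mapsto \wh X \) is a full embedding under which the monomorphisms correspond to the Borel injections.
The subsheaves of \( \wh X \) form a Heyting algebra, whose elements are the truth values of statements with a parameter in \( X \).
A subsheaf \( S \) is \defword{decidable} if \( S \vee \neg S = \wh X \).
\begin{propn}[{\cite[\S3.1]{HLS}}] \label{propn:decidable}
  The decidable subsheaves of \( \wh X \) are exactly the sheaves \( \wh B \) with \( B \subset X \) Borel.
\end{propn}

\section{Cardinals in the Borel topos} \label{sec:cardinals}
From now on, \( T \) denotes the space \( \Cantor \) in its role as a space of parameters.

\begin{defn}
  A \defword{family} is a standard Borel space \( P \) with a Borel map \( p \colon P \to T \); its fibres are written \( P_t \).
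  We write \( P \le Q \) if there is a Borel injection \( P \to Q \) commuting with the maps to \( T \), and we let \( \Card \) be the poset obtained from this preorder.
  The family given by the identity map of \( T \) is denoted by \( \tm \).
\end{defn}

The least element of \( \Card \) is the empty family, and the greatest is \( T \times \Cantor \).
Since injective Borel maps have Borel images \cite[Theorem~15.1]{Kec}, every family is isomorphic to a Borel subset of \( T \times \Cantor \).
By Proposition~\ref{propn:decidable}, the families are therefore the decidable subsets of \( \Cantor \) in the slice topos \( \Einc / \wh T \), and \( P \le Q \) says that there is a monomorphism from \( P \) to \( Q \) in that topos.

The truth value \( \sem{P \text{ is inhabited}} \) is the image of \( \wh P \to \wh T \).
It consists of the Borel maps \( Y \to T \) which have a Borel lift to \( P \), because lifts on the pieces of a countable Borel partition of \( Y \) can be combined.

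\begin{propn} \label{propn:meet}
  For a family \( P \), the following are equivalent:
  \begin{enumerate}[(i)]
  \item \( \tm \) and \( P \) have a meet in \( \Card \).
  \item The set \( p(P) \) is Borel, and \( p \) has a Borel section over it.
  \item The truth value \( \sem{P \text{ is inhabited}} \) is decidable.
  \end{enumerate}
\end{propn}
\begin{proof}
  Up to isomorphism, the common lower bounds of \( \tm \) and \( P \) are the Borel sets \( B \subset T \) over which \( p \) has a Borel section, ordered by inclusion.
  These are all contained in \( p(P) \), and they include every singleton from \( p(P) \).
  So there is a greatest one if and only if (ii) holds.

  The subsheaf in (iii) equals \( \wh B \), for a Borel set \( B \), exactly when \( p \) has image in \( B \) and the inclusion of \( B \) lifts to \( P \).
  Hence (ii) and (iii) are equivalent by Proposition~\ref{propn:decidable}.
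\end{proof}

A join with \( \tm \) decides something weaker.
\begin{propn} \label{propn:join}
  If \( \tm \) and \( P \) have a join in \( \Card \), then some Borel set \( B \subset T \) contains every \( t \) with \( \lvert P_t \rvert = 1 \) and no \( t \) with \( P_t = \emptyset \).
\end{propn}
\begin{proof}
  Let \( J \) be the join, with injections \( \sigma \colon T \to J \) and \( h \colon P \to J \) over \( T \).
  The set \( B = \set{t \mid \sigma(t) \in h(P)} \) is Borel, and it contains no \( t \) with \( P_t = \emptyset \).

  Suppose \( P_t = \set{w} \).
  The family \( T \sqcup (P \setminus \set{w}) \) is an upper bound of \( \tm \) and \( P \), since we may send \( w \) to \( t \).
  Its fibre over \( t \) is a single point, so the same is true of \( J \).
  Thus \( \sigma(t) = h(w) \), and \( t \in B \).
\end{proof}

The next argument is the Borel inseparability of the well-founded trees from the trees with a unique branch, which is due to Becker (see \cite[\S35]{Kec}).
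\begin{cor} \label{cor:card-not-lattice}
  There is a family \( P \) such that \( \tm \) and \( P \) have neither a meet nor a join in \( \Card \).
\end{cor}
\begin{proof}
  Identify \( T \) with the space of subsets of \( \N^{<\N} \), and let
  \[
    P = \set{(t,y) \in T \times \N^\N \mid y \uhr k \in t \text{ for all } k}.
  \]
  If there were a meet or a join, there would be a Borel set \( B \) as in Proposition~\ref{propn:join}; in the case of a meet, we may take \( B = p(P) \) by Proposition~\ref{propn:meet}.

  Any Borel set \( A \subset \N^\N \) is the image of a closed subset of \( \N^\N \) under a continuous injection \cite[Theorem~13.7]{Kec}, and hence is the injective projection of the set of branches of a tree \( S \) on \( \N \times \N \).
  The section \( S(x) \in T \) depends continuously on \( x \), and it has exactly one branch if \( x \in A \) and none otherwise.
  So every Borel subset of \( \N^\N \) is a continuous preimage of \( B \).
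  This is impossible, as the Borel hierarchy does not collapse \cite[Theorem~22.4]{Kec}.
\end{proof}

\section{The cardinals as an interval} \label{sec:interval}
\subsection{A rigid family} \label{subsec:rigid}
Fix distinct primes \( q_s \ge 5 \), indexed by the finite binary strings \( s \), such that
\begin{equation} \label{eq:primes}
  q_s \text{ does not divide } \lvert \SL_2(\FF_{q_{s'}}) \rvert = q_{s'}(q_{s'}-1)(q_{s'}+1) \quad\text{for } s \ne s'.
\end{equation}
Such primes exist by Dirichlet's theorem: choose them one at a time in increasing order, each congruent to \( 2 \) modulo all of the earlier ones.

Let \( \bG = \prod_s \SL_2(\FF_{q_s}) \).
For \( t \in T \), let \( G_t \) be the closed subgroup of \( \bG \) given by the product of the factors for which \( s \) is an initial segment of \( t \), and let \( \mu_t \) be its Haar probability measure.
The set \( \set{(t,z) \mid z \in G_t} \) is closed, and \( \mu_t \) depends continuously on \( t \) as a measure on \( \bG \).

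The group \( \Gamma = \SL_2(\Z) \) embeds densely into \( G_t \) by reduction modulo the relevant primes.
It therefore acts freely and ergodically on \( (G_t, \mu_t) \) by left translation, and these actions together form a continuous action on \( \set{(t,z) \mid z \in G_t} \).
We let \( R_t \) be the orbit equivalence relation on \( G_t \).
More generally, for a non-empty finite set \( u \subset T \), we let \( R_u \) be the orbit equivalence relation of the free ergodic action of \( \Gamma^u \) on \( G_u = \prod_{t \in u} G_t \), with its Haar measure.
Sets \( u \) with more than one element are needed only in \S\ref{sec:theory}.

\begin{propn} \label{propn:rigid}
  Let \( \theta \) be an a.e.\ reduction of \( R_u \) to \( R_v \).
  Then \( u \subset v \).
  If \( u = v \), then the image of \( \theta \) is not a null set.
\end{propn}
\noindent
This is proved by Ioana's method from \cite{Ioa}.
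We give the details in Appendix~\ref{sec:rigid-proof}.

\begin{defn}
  For a family \( P \), we let \( R[P] \) be the equivalence relation on
  \[
    \set{(w,z) \mid w \in P,\ z \in G_{p(w)}}
  \]
  which relates \( (w,z) \) to \( (w',z') \) when \( w = w' \) and \( z \mathrel{R_{p(w)}} z' \).
  A Borel subset \( Y \) of this space is \defword{fibrewise null} if \( \mu_{p(w)}(Y_w) = 0 \) for every \( w \in P \).
\end{defn}

\subsection{Codes for null sets} \label{subsec:null}
One of the main theorems of \cite{HLS} says that a Borel family of Borel sets has a Borel family of codes, once the parameter space is replaced by a cover.
We cannot pass to a cover, but we only need a code for some null \emph{superset} of each set.
Such codes are provided by the following parametrized form of the regularity of measures.

For a compact zero-dimensional metrizable space \( X \), let \( \Clop(X) \) be the countable set of its clopen subsets.
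A \defword{test} for a probability measure \( \nu \) on \( X \) is a sequence \( c \in \Clop(X)^\N \) with \( \sum_k \nu(c_k) < \infty \).
By the Borel-Cantelli lemma, the set \( \limsup_k c_k \) is then \( \nu \)-null.

\begin{lem} \label{lem:codes}
  Let \( P \) be a standard Borel space, let \( w \mapsto \nu_w \) be a Borel assignment of probability measures on \( X \), and let \( B \subset P \times X \) be a Borel set with \( \nu_w(B_w) = 0 \) for all \( w \).
  Then there is a Borel map \( w \mapsto c(w) \) such that \( c(w) \) is a test for \( \nu_w \) and \( B_w \subset \limsup_k c_k(w) \) for all \( w \).
\end{lem}
\begin{proof}
  Call a Borel set \( A \subset P \times X \) \emph{approximable} if for every \( \varepsilon > 0 \) there is a Borel map \( d \colon P \to \Clop(X)^\N \) such that, for all \( w \), the set \( U_w = \bigcup_k d_k(w) \) contains \( A_w \) and satisfies \( \nu_w(U_w \setminus A_w) \le \varepsilon \).

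  The finite unions of products of a Borel set with a clopen set are approximable, and they form an algebra generating the Borel sets.
  A union of approximable sets \( A^j \) is approximable, using the error \( \varepsilon 2^{-j-1} \) for \( A^j \).
  If \( A \) is a decreasing intersection of approximable sets \( A^j \), then the least \( j \) with \( \nu_w(A^j_w \setminus A_w) \le \varepsilon/2 \) is a Borel function of \( w \), and at \( w \) we may use an approximation of this \( A^j \) with error \( \varepsilon/2 \).
  By the monotone class theorem, every Borel set is approximable.

  Now approximate \( B \) with error \( 2^{-j} \) for each \( j \), make the terms of each of the resulting sequences pairwise disjoint, and merge them into one sequence \( c(w) \).
  Then \( \sum_k \nu_w(c_k(w)) \le 2 \), and each point of \( B_w \) lies in one term for every \( j \).
\end{proof}

\begin{defn} \label{defn:absorber}
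  For \( t \in T \) and a test \( c \in \Clop(\bG)^\N \) for \( \mu_t \), let \( Y_{t,c} \) be the \( R_t \)-saturation of \( G_t \cap \limsup_k c_k \); this is a null set.
  We let \( N \) be the equivalence relation on the standard Borel space
  \[
    \set{(r,t,c,z) \mid r \in \Cantor,\ t \in T,\ c \text{ is a test for } \mu_t,\ z \in Y_{t,c}}
  \]
  which relates \( (r,t,c,z) \) to \( (r',t',c',z') \) when \( (r,t,c) = (r',t',c') \) and \( z \mathrel{R_t} z' \).
\end{defn}

\begin{lem} \label{lem:absorb}
  The relation \( N \) has the following properties.
  \begin{enumerate}[(i)]
  \item \( N \oplus N \le_B N \).
  \item If \( P \) is a family and \( Y \) is invariant and fibrewise null, then \( N \oplus (R[P] \uhr Y) \le_B N \).
  \item There is no \( t \) with \( R_t \leae N \).
  \end{enumerate}
\end{lem}
\begin{proof}
  For (i), apply a Borel injection \( \Cantor \sqcup \Cantor \to \Cantor \) to the coordinate \( r \).

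  For (ii), choose a Borel injection \( \iota \colon P \to \Cantor \), and let \( c(w) \) be given by Lemma~\ref{lem:codes} for \( Y \) and the measures \( \mu_{p(w)} \).
  Then \( (w,z) \mapsto (\iota(w), p(w), c(w), z) \) reduces \( R[P] \uhr Y \) to \( N \), and we conclude by (i).

  For (iii), the first three coordinates of an a.e.\ reduction would be almost everywhere equal to some \( (r,t',c) \).
  The last coordinate would then give an a.e.\ reduction of \( R_t \) to \( R_{t'} \) with image in the null set \( Y_{t',c} \), contrary to Proposition~\ref{propn:rigid}.
\end{proof}

\subsection{Internal injections = external reductions} \label{subsec:interval}
For a family \( P \), put
\[
  \Phi(P) = N \oplus R[P].
\]
This relation is induced by a free Borel action of the virtually free group \( \SL_2(\Z) \), so it is treeable \cite[\S3]{JKL}.

\begin{thm} \label{thm:interval}
  The map \( \Phi \) is an isomorphism from \( \Card \) onto the interval \( [N, \Phi(T \times \Cantor)] \) of \( \DD \).
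\end{thm}
\begin{proof}
  A Borel injection \( h \colon P \to Q \) over \( T \) gives the reduction \( (w,z) \mapsto (h(w),z) \) of \( R[P] \) to \( R[Q] \).
  So \( \Phi \) is monotone, and it takes values in the stated interval.

  Next, suppose that \( f \) reduces \( \Phi(P) \) to \( \Phi(Q) \), and fix \( w \in P_t \).
  By ergodicity and Lemma~\ref{lem:absorb}~(iii), the point \( f(w,z) \) lies in the summand \( R[Q] \) for almost every \( z \in G_t \), and its first coordinate is almost everywhere equal to some \( h(w) \in Q \).
  Its second coordinate is then an a.e.\ reduction \( \theta_w \) of \( R_t \) to \( R_{t'} \), where \( h(w) \in Q_{t'} \), and Proposition~\ref{propn:rigid} gives \( t' = t \).
  Thus \( h \) is a map over \( T \).
  It is Borel because its graph is defined by the Borel condition
  \[
    h(w) = w' \iff \mu_{p(w)}\big(\set{z \mid f(w,z) \in \set{w'} \times \bG}\big) = 1.
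  \]
  If \( h(w_0) = h(w_1) \) with \( w_0 \ne w_1 \), then, since \( f \) is a reduction, the images of \( \theta_{w_0} \) and \( \theta_{w_1} \) have disjoint saturations.
  These are Borel by Lemma~\ref{lem:splitting}, so one of them is null by ergodicity, which contradicts Proposition~\ref{propn:rigid}.
  Hence \( h \) is injective and \( P \le Q \).

  It remains to prove surjectivity.
  Write \( Q = T \times \Cantor \), and let \( E \) be a countable Borel equivalence relation with \( N \le_B E \le_B \Phi(Q) \).
  By Lemma~\ref{lem:splitting}~(i), we have \( E \sim_B N' \oplus (R[Q] \uhr Y) \), where \( N' \le_B N \) and \( Y \) is an invariant Borel set.
  By Lemma~\ref{lem:absorb}~(i) and Lemma~\ref{lem:splitting}~(ii), it follows that
  \[
    E \sim_B N \oplus E \sim_B N \oplus (R[Q] \uhr Y).
  \]
  Each section \( Y_w \) is null or conull.
  Let \( P \subset Q \) be the Borel set of those \( w \) for which it is conull, and let \( Y' \) be the underlying space of \( R[P] \).
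  Both \( Y \setminus Y' \) and \( Y' \setminus Y \) are invariant and fibrewise null, so two applications of Lemma~\ref{lem:absorb}~(ii) give
  \[
    E \sim_B N \oplus \big(R[Q] \uhr (Y \cap Y')\big) \sim_B N \oplus (R[Q] \uhr Y') = \Phi(P). \qedhere
  \]
\end{proof}

\begin{cor} \label{cor:not-lattice}
  With \( P \) as in Corollary~\ref{cor:card-not-lattice}, the treeable relations \( \Phi(\tm) \) and \( \Phi(P) \) have neither a meet nor a join in \( \DD \).
\end{cor}
\begin{proof}
  A meet or join of two elements of a closed interval belongs to that interval, and is their meet or join there.
  So this follows from Theorem~\ref{thm:interval} and Corollary~\ref{cor:card-not-lattice}.
\end{proof}
\noindent
For the same reason, the treeable elements of \( \DD \) do not form a lattice in their own right.

\subsection{Examples of intervals} \label{subsec:examples}
We record what Theorem~\ref{thm:interval} says about two simple parts of \( \Card \), and then a variant of the theorem.

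\subsubsection{Decidable truth values}
The families below \( \tm \) are the Borel subsets of \( T \).
So the interval \( [N, \Phi(\tm)] \) is isomorphic to the Boolean algebra of Borel subsets of \( \Cantor \), which sharpens the embedding theorem of \cite{AK}.
In particular, the power set of any countable set is an interval of \( \DD \).

\subsubsection{Integer multiples}
The families concentrated over a single \( t \in T \) are just standard Borel spaces, which are classified by their cardinalities \( 0, 1, 2, \ldots, \aleph_0, 2^{\aleph_0} \).
They give an interval of order type \( \omega + 2 \).
If \( E = N \oplus R_t \), then the family with \( k \ge 1 \) points corresponds to \( kE \), so \( (k+1)E \) covers \( kE \) for all finite \( k \ge 1 \).
Non-smooth relations whose multiples are strictly increasing were first constructed by Thomas \cite{Tho}.

\subsubsection{Invariant embeddings}
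Write \( E \sqsubseteq^i_B F \) if \( E \) is Borel isomorphic to the restriction of \( F \) to an invariant Borel set.
By the Schr\"oder-Bernstein argument, this partially orders the Borel isomorphism types.
Lemma~\ref{lem:splitting} is immediate for \( \sqsubseteq^i_B \), and all of the reductions constructed in Lemma~\ref{lem:absorb} and Theorem~\ref{thm:interval} are embeddings of this kind.
So the same proof identifies \( \Card \) with an interval of the poset of isomorphism types of countable Borel equivalence relations, and this poset is not a lattice either.

\section{The first-order theory of Borel reducibility} \label{sec:theory}
Let \( \cK \) be a class of analytic equivalence relations containing all of the countable Borel ones, and let \( \DD_\cK \) be the poset of its bireducibility classes.
We follow the usual strategy for degree structures \cite{Sim,NS}: first code a model of arithmetic using parameters, and then recognize the correct parameters by quantifying over countable sets.

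\subsection{Coding graphs} \label{subsec:graphs}
Given parameters \( \vec p = (n,b,l,m) \) in \( \DD_\cK \), consider the formulas
\begin{align*}
  \Vtx(a) \ :\equiv\ {} & a \text{ covers } n \ \wedge\ a \le b, \\
  \Edg(a,a') \ :\equiv\ {} & a \ne a' \ \wedge\ \exists x\, \exists y\, \Big( x \le l \ \wedge\ x \not\le m \ \wedge\ x \le y \ \wedge\ n \le y \\
  & \qquad\qquad \wedge\ \forall a''\, \big( \Vtx(a'') \wedge a'' \le y \to a'' = a \vee a'' = a' \big) \Big).
\end{align*}
They define a (symmetric, irreflexive) graph \( \Gr(\vec p) \).

\begin{propn} \label{propn:graphs}
  Every countable graph is isomorphic to \( \Gr(\vec p) \) for some \( \vec p \) in \( \DD_\cK \).
\end{propn}
\begin{proof}
  We may assume that the vertices form a set \( V \subset T \).
  Let \( W \) be the set of edges, regarded as two-element subsets of \( V \), and put
  \[
    A_t = N \oplus R_t, \qquad B = N \oplus \bigoplus_{t \in V} R_t, \qquad L = \bigoplus_{u \in W} R_u.
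  \]
  For \( u \in W \) and a test \( c \) for the Haar measure on \( G_u \), let \( Y_{u,c} \) be the \( R_u \)-saturation of \( \limsup_k c_k \).
  Let \( M \) be the countable Borel equivalence relation on the space of all triples \( (u,c,z) \) with \( z \in Y_{u,c} \) given by equality in the first two coordinates and by \( R_u \) in the last.
  We take \( \vec p = (N,B,L,M) \).

  We first establish four facts, in which \( X \) is any analytic equivalence relation.
  \begin{enumerate}[(a)]
  \item If \( R_t \leae N \oplus R_u \), then \( t \in u \).
  Also, \( R_u \not\le_B M \) for \( u \in W \).
  \item If \( V' \subset V \) and \( X \le_B N \oplus \bigoplus_{t \in V'} R_t \), then either \( X \le_B N \), or \( R_t \leae X \) for some \( t \in V' \).
  \item If \( X \le_B L \), then either \( X \le_B M \), or \( R_u \leae X \) for some \( u \in W \).
  \item If \( N \le_B X \) and \( R_t \leae X \), then \( A_t \le_B X \).
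  \end{enumerate}

  The first part of (a) follows from ergodicity, Lemma~\ref{lem:absorb}~(iii) and Proposition~\ref{propn:rigid}.
  For the second, a reduction would give an a.e.\ reduction of \( R_u \) to some \( R_v \), with \( v \in W \), whose image lies in a null set \( Y_{v,c} \).
  Since \( u \) and \( v \) both have two elements, this contradicts Proposition~\ref{propn:rigid}.

  For (b), apply Lemma~\ref{lem:all-or-nothing} to the given reduction and the inclusion of the summand \( R_t \), for each \( t \in V' \).
  If no \( R_t \) reduces a.e.\ to \( X \), we obtain invariant null Borel sets \( Y_t \subset G_t \) with \( X \le_B N \oplus \bigoplus_{t \in V'} (R_t \uhr Y_t) \), and so \( X \le_B N \) by Lemma~\ref{lem:absorb}~(ii).
  The proof of (c) is the same, using that each null Borel subset of \( G_u \) is contained in some \( Y_{u,c} \) by Lemma~\ref{lem:codes}.

  For (d), apply Lemma~\ref{lem:all-or-nothing} to the two given maps into \( X \).
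  Its first alternative is excluded by Lemma~\ref{lem:absorb}~(iii), so the two maps combine to a reduction of \( N \oplus (R_t \uhr C) \) to \( X \), for some invariant conull \( C \).
  By Lemma~\ref{lem:absorb}~(ii), we have \( A_t \le_B N \oplus (R_t \uhr C) \).

  We can now compute the vertices of \( \Gr(\vec p) \).
  The relations \( A_t \) lie strictly above \( N \) by Lemma~\ref{lem:absorb}~(iii), and they are pairwise incomparable by (a).
  By (b) and (d), any \( X \) with \( N <_B X \le_B B \) lies above some \( A_t \) with \( t \in V \).
  Hence the vertices are exactly the \( A_t \) with \( t \in V \).

  Finally, we compute the edges.
  If \( u = \set{t,t'} \in W \), then by (a), \( \Edg(A_t,A_{t'}) \) is witnessed by \( x = R_u \) and \( y = N \oplus R_u \).
  Conversely, suppose that \( x \) and \( y \) witness \( \Edg(A_t,A_{t'}) \).
  By (c), we have \( R_u \leae x \le_B y \) for some \( u \in W \).
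  By Fubini's theorem, we may fix either coordinate of an a.e.\ reduction of \( R_u \) so as to obtain an a.e.\ reduction of the other factor.
  So \( R_{t''} \leae y \) for both \( t'' \in u \), and hence \( A_{t''} \le_B y \) by (d).
  The last clause of \( \Edg \) now forces \( u = \set{t,t'} \).
\end{proof}

\subsection{Coding countable sets} \label{subsec:sets}
We next show that in \( \DD \), for \emph{arbitrary} parameters, every countable set of vertices is cut out by a single element.
The ingredients are standard in the theory of cardinal algebras \cite{Tar,KM}, but we argue directly.

\begin{lem} \label{lem:sets}
  Let \( n \in \DD \), and let \( S \) be a countable set of elements covering \( n \).
  Then there is \( y \in \DD \) such that \( S = \set{a \mid a \text{ covers } n \text{ and } a \le y} \).
\end{lem}
\begin{proof}
  Let \( E \) represent \( n \), and say that a countable Borel equivalence relation \( D \) is \emph{absorbed} if \( E \oplus D \le_B E \).
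  We first check that a countable sum \( D \) of absorbed relations is absorbed.
  List the summands as \( D'_0, D'_1, \ldots \), each one infinitely often, and let \( f_i \) reduce \( E \oplus D'_i \) to \( E \).
  Applying \( f_0 \circ f_1 \circ \cdots \circ f_i \) to the points of \( D'_i \) gives a reduction of \( \aleph_0 D \) to \( E \).
  Since \( \aleph_0 D \oplus D \le_B \aleph_0 D \), Lemma~\ref{lem:splitting}~(ii) shows that \( D \) is absorbed.

  By Lemma~\ref{lem:splitting}~(i), each \( a \in S \) has the form \( E \oplus H_a \).
  Let \( y = E \oplus \bigoplus_{a \in S} H_a \), which lies above every element of \( S \).
  Suppose that some \( a' \notin S \) covers \( n \) and lies below \( y \).
  Write \( a' = E \oplus D \), and fix a reduction \( f \) of \( E \oplus D \) to \( E \oplus \bigoplus_a H_a \).

  Starting from a point of \( D \), we may apply \( f \) repeatedly for as long as we land in the summand \( E \).
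  This splits \( D \) into invariant Borel pieces: \( D_\infty \), on which the process never stops, and \( D_a \), on which it stops in \( H_a \).
  We claim that every piece is absorbed.

  Let \( X_\infty \) be the set of points of \( E \) all of whose iterates lie in \( E \).
  The map which is \( f \) on \( X_\infty \) and on \( D_\infty \), and is the identity on the rest of \( E \), reduces \( E \oplus D_\infty \) to \( E \).

  Sending a point of \( D_a \) to its last iterate reduces \( D_a \) to \( H_a \).
  Indeed, suppose that the last iterates \( f^i(x) \) and \( f^j(x') \) are equivalent, with \( 1 \le i \le j \).
  Then \( x \) is equivalent to \( f^{j-i}(x') \), which forces \( i = j \), since otherwise the latter point lies in \( E \).
  It follows that \( E \oplus D_a \) lies above \( n \) and below both \( a \) and \( a' \).
  As these are distinct covers of \( n \), the relation \( D_a \) is absorbed.

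  Hence \( D \) is absorbed, contradicting \( n < a' \).
\end{proof}

\subsection{Second-order arithmetic} \label{subsec:arithmetic}
Fix a countable graph in which \( (\N, 0, S, +, \times) \) is first-order definable.
For example, take a vertex for each natural number and for each pair \( (i,j) \) of natural numbers, and four further vertices for each pair, joining it to \( i \), \( j \), \( i+j \) and \( ij \) respectively.
Then mark these six kinds of vertex by attaching between one and six new leaves to each.

Applying the defining formulas to \( \Gr(\vec p) \) gives a structure \( \fM(\vec p) \), whose domain is a set of vertices.
It is a first-order property of \( \vec p \) that \( \fM(\vec p) \) is a model of Robinson arithmetic, and by Proposition~\ref{propn:graphs}, there are parameters for which it is the standard model.

\begin{thm} \label{thm:theory}
  The theory of \( (\DD_\cK, \le) \) is undecidable for every class \( \cK \) as above.
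  The theory of \( (\DD, \le) \) is computably isomorphic to true second-order arithmetic.
\end{thm}
\begin{proof}
  Consider the sentences which hold in all those \( \fM(\vec p) \) that are models of Robinson arithmetic.
  They form a consistent extension of Robinson arithmetic, which is therefore undecidable \cite{TMR}.
  It is computably reducible to the theory of \( \DD_\cK \), and this proves the first claim.

  Now work in \( \DD \).
  Say that \( y \) \emph{codes} the set of elements of \( \fM(\vec p) \) lying below it.
  Call \( \vec p \) \emph{correct} if \( \fM(\vec p) \) is a model of Robinson arithmetic in which the only coded set containing \( 0 \) and closed under successor is the whole model.
  This is a first-order condition, and some parameters satisfy it.
  If \( \vec p \) is correct, then the countable set \( \set{0, S0, SS0, \ldots} \) is coded by Lemma~\ref{lem:sets}, so \( \fM(\vec p) \) is standard.
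  By the same lemma, all of its subsets are coded.
  Hence a sentence of second-order arithmetic is true if and only if it holds in \( \fM(\vec p) \) for all correct \( \vec p \), with the set quantifiers ranging over coded sets.
  The latter is a first-order statement about \( \DD \).

  In the other direction, countable Borel equivalence relations and Borel maps have real codes, and the set of codes and the relation of reducibility between them are definable in second-order arithmetic.
  So each sentence about \( \DD \) translates into one of second-order arithmetic.
  Both translations are computable and injective, and Myhill's isomorphism theorem finishes the proof.
\end{proof}

Since the proof takes place in ZFC, we can apply it to any statement of second-order arithmetic which is independent of ZFC.
For example:
\begin{cor}
  There is a sentence in the language of partial orders which, provably in ZFC, holds in \( \DD \) if and only if every real is constructible.
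\end{cor}

Lemma~\ref{lem:sets} relies on Lemma~\ref{lem:splitting}, and so on countability.
For larger classes, we can do without it if we are allowed to mention sums.
\begin{propn}
  If \( \cK \) is the class of all Borel or of all analytic equivalence relations, then the theory of \( (\DD_\cK, \le, \oplus) \) is computably isomorphic to true second-order arithmetic.
\end{propn}
\begin{proof}
  Add to the definition of correctness that \( n \oplus n = n \), and that every common lower bound of two distinct vertices lies below \( n \).
  The parameters from Proposition~\ref{propn:graphs} satisfy these conditions, by Lemma~\ref{lem:absorb}~(i) and facts (a) and (b) in the proof of that proposition.

  Under these conditions, any countable set \( S \) of vertices is coded by its sum.
  Indeed, if a vertex \( a' \notin S \) reduces to \( \bigoplus_{a \in S} a \), then it splits into invariant Borel pieces, each of which is a common lower bound of \( a' \) and some \( a \in S \).
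  So \( a' \le \aleph_0 n \).
  But iterating a reduction of \( n \oplus n \) to \( n \) shows that \( \aleph_0 n \le n \), which contradicts \( n < a' \).
  The rest of the proof is the same as for Theorem~\ref{thm:theory}.
\end{proof}

\begin{rmk}
  For these two classes, we have not determined the exact complexity of the theory of \( \le \) alone.
\end{rmk}

\appendix

\section{Proof of Proposition~\ref{propn:rigid}} \label{sec:rigid-proof}
We will show that a reduction agrees, on a set of positive measure and up to translations, with a continuous homomorphism.
This part of the argument is Ioana's \cite{Ioa}.
The choice of primes then determines what the homomorphism can be.

The one deep input is Selberg's theorem \cite{Sel}, in the following form (see \cite[\S4.4]{Lub}).
Let \( \Sigma \subset \SL_2(\Z) \) consist of \( \left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right) \) and \( \left(\begin{smallmatrix} 1 & 0 \\ 1 & 1 \end{smallmatrix}\right) \).
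Then there is a constant \( \kappa \) such that, for every \( k \ge 1 \) and every real function \( \xi \) on \( \SL_2(\Z/k\Z) \) with the uniform probability measure,
\[
  \Var(\xi) \le \kappa \sum_{\gamma \in \Sigma} \lVert \gamma \xi - \xi \rVert_2^2.
\]
By the Chinese remainder theorem, \( G_t \) is an inverse limit of such groups, so the inequality holds for all \( \xi \in L^2(G_t) \).
On a product space, the variance of a function is at most the sum of its expected variances in the separate coordinates.
So the inequality also holds on \( G_u \), with \( \Sigma \) replaced by the finite set \( \Sigma_u \subset \Gamma^u \) of elements having one coordinate in \( \Sigma \) and the others trivial.
Writing \( \mu \) for the Haar measure on \( G_u \), we thus have
\begin{equation} \label{eq:expansion}
  \mu(A)(1 - \mu(A)) \le \kappa \sum_{\gamma \in \Sigma_u} \mu(\gamma A \mathbin{\triangle} A)
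\end{equation}
for every Borel set \( A \subset G_u \).

Now let \( \theta \colon C \to G_v \) be an a.e.\ reduction of \( R_u \) to \( R_v \), with \( C \) invariant.

\begin{lem} \label{lem:homomorphism}
  There are an open subgroup \( U \subset G_u \), a continuous homomorphism \( \delta \colon U \to G_v \), a point \( x_0 \in C \), and a Borel set \( A \subset U \) of positive measure, such that \( x_0 a \in C \) and \( \theta(x_0 a) = \theta(x_0) \delta(a) \) for all \( a \in A \).
\end{lem}
\begin{proof}
  Since \( \Gamma^v \) acts freely, the equation \( \theta(\gamma x) = \alpha(\gamma,x)\theta(x) \) defines a Borel map \( \alpha \colon \Gamma^u \times C \to \Gamma^v \).
  This map takes countably many values, and right translation is continuous in measure.
  So there is an open subgroup \( U \) such that, for all \( a \in U \),
  \[
    \kappa \sum_{\gamma \in \Sigma_u} \mu\big(\set{x \mid \alpha(\gamma,xa) \ne \alpha(\gamma,x)}\big) < \frac{3}{16}.
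  \]

  For \( a \in U \), define \( \rho_a(x) = \theta(x)^{-1}\theta(xa) \) on the conull set \( C \cap Ca^{-1} \).
  We have \( \rho_a(\gamma x) = \rho_a(x) \) whenever \( \alpha(\gamma,xa) = \alpha(\gamma,x) \).
  By \eqref{eq:expansion}, the preimage under \( \rho_a \) of any Borel set therefore has measure less than \( 1/4 \) or greater than \( 3/4 \).
  In any finite Borel partition of \( G_v \), some piece must be of the second kind, since otherwise a union of pieces would be of neither kind.
  Applying this to a refining sequence of clopen partitions whose mesh tends to zero, we find a point \( \delta(a) \in G_v \), necessarily unique, with
  \[
    \mu\big(\set{x \mid \rho_a(x) = \delta(a)}\big) \ge 3/4.
  \]

  We have \( \rho_{ab}(x) = \rho_a(x)\rho_b(xa) \) almost everywhere, and three sets of measure at least \( 3/4 \) meet in a set of positive measure.
  Hence \( \delta(ab) = \delta(a)\delta(b) \).
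  The graph of \( \delta \) is Borel, so \( \delta \) is a Borel homomorphism, and thus continuous \cite[Theorem~9.10]{Kec}.
  Finally, by Fubini's theorem, there is \( x_0 \in C \) for which \( A = \set{a \in U \mid x_0 a \in C \text{ and } \rho_a(x_0) = \delta(a)} \) has positive measure.
\end{proof}

\begin{lem} \label{lem:kernel}
  The kernel of \( \delta \) is finite.
\end{lem}
\begin{proof}
  If \( a,a' \in A \) and \( \delta(a) = \delta(a') \), then \( \theta(x_0 a) = \theta(x_0 a') \), so \( x_0 a \) and \( x_0 a' \) are \( R_u \)-equivalent.
  Thus \( A \) meets each coset of the compact group \( \ker \delta \) in a countable set.
  If \( \ker \delta \) were infinite, its Haar measure would be non-atomic, and integrating over the cosets would give \( \mu(A) = 0 \).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:rigid}]
  The group \( G_u \) is a product of factors \( K_{t,s} = \SL_2(\FF_{q_s}) \), one for each \( t \in u \) and each initial segment \( s \) of \( t \), and similarly for \( G_v \).
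  Fix \( t \in u \).
  For all sufficiently long initial segments \( s \) of \( t \), the following hold:
  \begin{itemize}
  \item \( K_{t,s} \subset U \), since \( U \) is open;
  \item \( \delta \) is injective on \( K_{t,s} \), by Lemma~\ref{lem:kernel};
  \item no element of \( u \cup v \) other than \( t \) extends \( s \).
  \end{itemize}
  The group \( K_{t,s} \) is generated by elements of order \( q_s \).
  By \eqref{eq:primes}, its image under \( \delta \) projects trivially to each factor \( K_{t',s'} \) of \( G_v \) with \( s' \ne s \).
  This image is non-trivial, so some element of \( v \) extends \( s \), and that element must be \( t \).
  Hence \( u \subset v \).
  Moreover, \( \delta \) maps \( K_{t,s} \) injectively into, and so onto, the factor \( K_{t,s} \) of \( G_v \).

  Now suppose \( u = v \).
  Then the closed subgroup \( \delta(U) \) contains all but finitely many factors of \( G_v \), so it is open.
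  Since \( \delta \) takes the Haar measure of \( U \) to that of \( \delta(U) \), preimages of null sets under \( \delta \) are null.
  The set \( A \) has positive measure, so \( \delta(A) \) is not null, and the image of \( \theta \) contains its translate \( \theta(x_0)\delta(A) \).
\end{proof}

\end{document}
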